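\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{mathtools,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\def\eps{\varepsilon}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\One{\mathbf{1}}
\DeclareMathOperator{\Cat}{Cat}

\title{Long loops in the infinite noodle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

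\begin{abstract}
The infinite noodle is the union of two independent uniform non-crossing matchings of $\Z$.
We prove that, for some $\delta>0$ and all large $k$, the component of the origin has at least $k$ points with probability at least $k^{-1+\delta}$. In particular, its expected size is infinite.
We also prove that a uniform meandric system of size $n$ typically has a loop with at least $n^{1/2+\delta}$ points.
The exponents available in the literature were about $2.6$ in place of $1-\delta$, and about $0.28$ in place of $1/2+\delta$.
The proof reads the exploration of a loop as a random cutting of two trees, and combines this with a surgery that reroutes the horizontal line while keeping all the loops.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Our main result}
Give each point of $\Z$ an upper and a lower arrow, each pointing right or left with probability $1/2$, independently of all the others. Read as parentheses, the upper arrows almost surely define a non-crossing perfect matching of $\Z$, which we draw with arcs above the line. The lower arrows define a second one, drawn below. The resulting graph, in which all degrees are $2$, is the \emph{infinite noodle} of \cite{CKST}. We write $\cC_0$ for the component of $0$, and $|\cC_0|\le\infty$ for its number of points.

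The finite version of the model is the \emph{uniform meandric system} of size $n$: a pair of independent uniform non-crossing perfect matchings of $\{1,\dots,2n\}$. Its components are called loops, and its local limit is the infinite noodle \cite{FT}.

Small components are well understood. For instance,
\[
\P(|\cC_0|=2)=\frac18\sum_{j\ge0}\Cat_j^2\,16^{-j}=\frac2\pi-\frac12,
\]
where $\Cat_j$ is the $j$-th Catalan number. Our main result concerns the other end of the distribution.

\begin{theorem}\label{thm:main}
There exists $\delta>0$ with the following properties.
\begin{itemize}
\item[(i)] For all large $k$, we have $\P(|\cC_0|\ge k)\ge k^{-1+\delta}$. In particular $\E\big[|\cC_0|^{1-\delta}\big]=\infty$, and the component of $0$ has infinite expected size.
\item[(ii)] For all large $n$, with probability at least $1-\exp(-n^\delta)$, a uniform meandric system of size $n$ has a loop with at least $n^{1/2+\delta}$ points.
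\end{itemize}
\end{theorem}

Both parts come from a statement about all macroscopic paths at once. A single arc can be very long, so a large diameter in $\Z$ does not make a path macroscopic. We say instead that a set is \emph{$(J,R)$-spread} if it contains $J$ points at mutual distances at least $R$.

\begin{theorem}\label{thm:paths}
There exist $\gamma\in(0,1/4)$ and an integer $J$ such that, with probability tending to $1$ as $n\to\infty$, every $(J,n^{1-\gamma})$-spread path of the infinite noodle contained in $[-n,n]$ has at least $n^{1/2+\gamma}$ points.
\end{theorem}

The value $1/2$ is a natural threshold. Each matching of size $n$ is dual to a uniform plane tree, whose branches have length of order $\sqrt n$. Theorem~\ref{thm:paths} says that macroscopic paths are polynomially longer than these branches, and this excess is what brings the exponent in (i) below $1$.

\subsection{Motivation: from shape probabilities to critical exponents}
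Bostan, F\'eray and Th\'evenin \cite{BFT} write the probability that $\cC_0$ has a prescribed shape in terms of tree-indexed sums of Catalan numbers, and they prove that it lies in $\mathbb Q[1/\pi]$. Behind these computations is the question of how large $\cC_0$ can be.

Borga, Gwynne and Park \cite{BGP} predict that the loops behave like interfaces of critical percolation on a random surface. This leads to the exponent $(2\sqrt2-1)/7\approx0.26$ for the tail of $|\cC_0|$, and to the size $n^{(3-\sqrt2)/2+o(1)}\approx n^{0.79}$ for the largest loop \cite[Conjectures 1.3 and 1.10]{BGP}. The latter agrees with the simulations of Kargin \cite{Kargin}; see also \cite{Wei} for a recent numerical study of the percolation picture.

On the rigorous side, Kargin proved that the largest loop has size at least of order $\log n$. Using Liouville quantum gravity, Borga, Gwynne and Park improved this to $n^{1/d-o(1)}$, and proved that $\P(|\cC_0|\ge k)\ge k^{-(d-1)-o(1)}$ \cite[Corollary 1.6 and Theorem 1.9]{BGP}. Here $d\in[3.55,3.64]$ is the dimension of the $\sqrt2$-Liouville quantum gravity metric. These bounds come from graph distances, and they leave open the possibility that $|\cC_0|$ has finite variance. Theorem~\ref{thm:main} shows that the mean cluster size diverges, as it should in a critical model. It also bounds the speed at which the exact probabilities of \cite{BFT} can add up.

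\begin{corollary}
There is $c>0$ such that, for all $k\ge1$, the shape probabilities of all meanders with at most $2k$ points add up to at most $1-ck^{-1+\delta}$.
\end{corollary}

\begin{remark}
We do not reach the conjectured exponents: our $\delta$ is very small, and we have not computed it. We also do not address the conjecture of \cite{CKST} that $\cC_0$ is almost surely finite, and our proofs do not assume it.
\end{remark}

\subsection{Ideas of the proof, and where they come from}
Call a point $x$ of a path \emph{exposed} if the earlier part of the path has no short lower arc passing under $x$, or no short upper arc passing over $x$. We count exposed points in two ways.

First, a $(J,R)$-spread path has at least about $\sqrt R$ exposed points. Indeed, each new arc cuts one of the two dual trees, and the law of this cut does not depend on where the path is. The same square root appears when one cuts down a random tree \cite{AP,Janson}.

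Second, only a fraction $R^{-c}$ of the points of such paths are exposed. To prove this, we keep the loops fixed and change the order in which the line visits their points. The elementary move is an edge exchange in one of the dual trees. Related moves, acting on the loop of a meander, were used by Heitsch and Tetali \cite{HT}. We gain a constant factor per scale, as in the Beurling estimate and in tortuosity bounds for random curves \cite{AB}. A single family of moves is not enough, because points close to very long arcs have to be treated separately.

Finally, spread paths exist for a parity reason. The use of parity to produce macroscopic loops is due to \cite{BGP}; we give a different argument, suited to our notion of spread.

\subsection{Notation and terminology}
An arc is written $(x,y)$ with $x<y$. Its \emph{type} is upper or lower. It \emph{encloses} the points strictly between $x$ and $y$, and it \emph{covers the origin} if $x\le0<y$. The arcs of a given type that cover the origin are nested, and the \emph{rank} of one of them is its position counted from the inside. An arc \emph{lies in} a set if both its endpoints do.

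A \emph{path} with $k$ steps is a sequence of distinct points $x_0,\dots,x_k$ joined by arcs of alternating types. Two maximal paths start at each point, one for each type of the first arc.

We set $W(r)=\{1-r,\dots,r\}$, and we let $\cF(r)$ be the $\sigma$-field generated by the arrows in $W(r)$. The letter $R$ always denotes a positive even integer. The constant $C$ may change from line to line.

\subsection{Outline of the paper}
Section~\ref{sec:cutting} contains the lower bound on the number of exposed points. Section~\ref{sec:moves} defines the surgery, and Section~\ref{sec:families} describes its two uses at a single scale. The scales are combined in Section~\ref{sec:rare}. We construct spread paths in Section~\ref{sec:existence}, and prove Theorems~\ref{thm:main} and~\ref{thm:paths} in Section~\ref{sec:proof}. Two estimates on simple random walks are postponed to Appendix~\ref{app}.

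\section{Spread paths have many exposed points}\label{sec:cutting}

\begin{definition}
Follow the maximal path from $0$ that starts with an upper arc. We denote by $\cE(r)$ the event that this path leaves $W(r)$, and that before leaving it uses no lower arc that lies in $W(r)$ and covers the origin.

A point $x$ is \emph{$r$-exposed} if $\cE(r)$ holds after translating the configuration by $-x$, and possibly exchanging the two types.
\end{definition}

The event $\cE(r)$ belongs to $\cF(r)$ and decreases with $r$.

\begin{proposition}\label{prop:cutting}
For each $\eps\in(0,1/2)$ there exist $J_0$ and $C$ such that, with probability at least $1-CR^{-3}$, every $(J_0,R)$-spread path starting at $0$ contains at least $R^{1/2-\eps}$ points that are $(R/2)$-exposed.
\end{proposition}

\begin{proof}
Fix the type of the first arc, and reveal the arcs of the maximal path $x_0=0,x_1,\dots$ one at a time, stopping if the loop closes. At time $t$ we reveal the arc leaving $x_t$.
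\smallskip

\emph{Fragments.}
For each type, consider the points that are not endpoints of a revealed arc of this type. Two of them belong to the same \emph{fragment} if they are enclosed by the same revealed arcs of this type. Conditioning on the exploration amounts to conditioning on the presence of the revealed arcs. Hence each finite fragment carries a uniform non-crossing matching, and the infinite fragment carries independent fair arrows.

Let $F_t$ be the fragment of $x_t$, for the type about to be revealed. The new arc splits the other points of $F_t$ into two parts; let $s_t$ be the size of the smaller one. The conditional probability that $s_t=2j$ is at most $2\Cat_j\Cat_{m-1-j}/\Cat_m$ if $|F_t|=2m$, in which case $j\le(m-1)/2$. It equals $2\Cat_j4^{-j-1}$ if $F_t$ is infinite. In both cases it is at most $C(j+1)^{-3/2}$, so
\begin{equation}\label{eq:cut}
\E\big[\min(s_t/R,1)\mid\text{past}\big]\le CR^{-1/2}.
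\end{equation}

\emph{Active times.}
A fragment is \emph{large} if it has at least $R$ points. Let $t_0$ be the first $t$ such that $\{x_0,\dots,x_t\}$ has diameter at least $R$. A time $t\ge t_0$ is \emph{active} if $F_t$ is large. In that case $x_t$ is $(R/2)$-exposed. Indeed, the reversed path $x_t,x_{t-1},\dots,x_0$ leaves $x_t+W(R/2)$, and a revealed arc of the type of $F_t$ that lies in this window and encloses $x_t$ would force $|F_t|<R$.

Let $N=\lceil R^{1/2-\eps}\rceil$, and let $\Sigma$ be the sum of $\min(s_t/R,1)$ over the first $N$ active times (over all of them, if there are fewer). Since $R^{\eps y}\le1+R^\eps y$ on $[0,1]$, the bound \eqref{eq:cut} gives
\[
\E[R^{\eps\Sigma}]\le(1+CR^{\eps-1/2})^N\le e^{2C}.
\]
With $j=\lceil3/\eps\rceil$, we get $\P(\Sigma\ge j)\le CR^{-3}$.

Assume now that $\Sigma<j$, that $k\ge t_0$, and that fewer than $N$ times $t<k$ are active. It is enough to show that $x_0,\dots,x_k$ is not $(10j+2,R)$-spread.
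\smallskip

\emph{Few points are used.}
Call a revealed arc \emph{major} if both parts that it creates are large. There is none before time $t_0-1$, and each major arc revealed after that time adds $1$ to $\Sigma$. So there are at most $j$ major arcs.

Let $V$ be the set of points that, after $k$ steps, are outside all large fragments of at least one type. It contains the path. Times before $t_0-1$ contribute at most $R$ points to $V$ in total, and time $t_0-1$ contributes at most $2R$. Later inactive times contribute nothing. An active time contributes at most $2+\min(s_t,R)$ points if it leaves a large part, and at most $2R$ otherwise. The second case destroys a finite large fragment, so it occurs at most once per major arc. Therefore
\[
|V|\le3R+2N+jR+2jR\le8jR.
\]

\emph{The path stays near the major arcs.}
Call \emph{anchors} the point $0$ and the endpoints of the major arcs. We claim that each $x_t$ is joined to an anchor by an interval contained in $V$.

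The major arcs of a given type divide the remaining points into regions. At all times each region contains at most one large fragment, because only major arcs increase the number of large fragments. Suppose that the arc from $x_t$ to $x_{t+1}$ is not major. Once it is revealed, one of its two sides within its region meets no large fragment, and so is contained in $V$. Start from $x_{t+1}$ and move along $\Z$ into that side. We stay in $V$ until we meet $x_t$ or an endpoint of a major arc, and this must happen since $V$ is finite. The claim follows by induction on $t$.

Thus the path is covered by at most $2j+1$ intervals of total size at most $8jR$. It has at most $10j+1$ points at mutual distances at least $R$.
\end{proof}

\section{Rerouting the line}\label{sec:moves}

\subsection{The move}
Take two arcs $(p,q)$ and $(u,v)$ of opposite types, with $p<u<q<v$. They define three \emph{blocks}
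\[
I_1=[p,u-1],\qquad I_2=[u,q],\qquad I_3=[q+1,v].
\]
We describe the move when $(p,q)$ is upper; in the other case, exchange the types. No upper arc leaves $I_1\cup I_2$, and no lower arc leaves $I_2\cup I_3$.

First, put the blocks in the order $I_3I_2I_1$, keeping the order within each block and keeping every arc. For the upper matching, this rotates the self-matched interval $I_1I_2$ cyclically and moves it past $I_3$. Neither operation creates a crossing, and the same is true for the lower matching. The only arrows that change are those of upper arcs between $I_1$ and $I_2$, and of lower arcs between $I_2$ and $I_3$.

\begin{example}
Take the upper arcs $(1,4),(2,3),(5,6)$ and the lower arcs $(1,2),(3,6),(4,5)$, which form one loop. For the pair $(1,4),(3,6)$, the new order of the points is $5,6,3,4,1,2$. The loop is unchanged, but the lower arc between $4$ and $5$ now passes under the gap between $3$ and~$4$.
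\end{example}

Second, we record where the cuts were made. We insert four pairs $a,\bar a,b,\bar b$ of adjacent new points, so as to obtain
\begin{equation}\label{eq:order}
b\ I_3\ a\ I_2\ \bar b\ I_1\ \bar a.
\end{equation}
We join $a$ to $\bar a$ by two nested upper arcs, and close each of these two pairs by a lower arc. We do the same for $b$ and $\bar b$, with the types exchanged. This adds two loops of four points, the \emph{markers}, and creates no crossing. The whole operation is called a \emph{move}. Its result, together with the outer arcs of the two markers, determines the original configuration and the two arcs that were chosen.

For $1\le r\le r'$, a move is \emph{$(r,r')$-local} if:
\begin{itemize}
\item $W(r)$ is contained in one block, and none of its arrows changes;
\item one of the two chosen arcs lies in $W(r')$.
\end{itemize}
We then number the result so that $W(r)$ stays in place. The family of local moves is invariant under exchanging the types and under the reflection $x\mapsto1-x$.

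\subsection{A counting lemma}
Let $\cX_{k,J}$ be the event that the set of points at most $k$ steps away from $0$ in $\cC_0$ is $(J,R)$-spread. Until the end of Section~\ref{sec:rare}, we fix $k$, $J$ and $R$; no constant will depend on them.

Let $\cY(r)$ be the event that there are $J$ points outside $W(r)$, at most $k$ steps away from $0$, such that between any two of them there are at least $R-1$ integers outside $W(r)$. These events decrease with $r$, and
\begin{equation}\label{eq:XY}
\cX_{k,J+1}\subset\cY(R/2),\qquad \cY(0)=\cX_{k,J}.
\end{equation}
For the inclusion, note that $W(R/2)$ contains at most one of the $J+1$ points. Discard this point, or, if there is none, a point closest to $W(R/2)$.

\begin{lemma}\label{lem:counting}
Let $\cG$ and $\cH$ be events. Suppose that for each configuration in $\cG$ we select measurably at least $n_1$ moves that are $(r,r')$-local and have their result in $\cH$. Suppose also that no configuration is the result of more than $n_2$ selected moves. Then, for all $\cZ\in\cF(r)$,
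\[
\P(\cZ\cap\cY(r')\cap\cG)\le4^8\,\frac{n_2}{n_1}\,\P(\cZ\cap\cY(r)\cap\cH).
\]
\end{lemma}

\begin{proof}
A local move preserves $\cZ$, the graph structure of $\cC_0$, and the relative order of the points outside $W(r')$. These points remain outside $W(r)$. So the move sends $\cZ\cap\cY(r')$ into $\cZ\cap\cY(r)$.

Classify the moves according to the two chosen arcs and the arrows on $[p,v]$. Within a class, the move replaces a fixed word by a fixed word with eight more points, and translates the two remaining half-lines. It is therefore injective, and it multiplies probabilities by $4^{-8}$. Summing over the classes gives the result.
\end{proof}

\subsection{Four random walks}
Read the arrows of one type at $1,2,\dots$, or at $0,-1,\dots$. Count $+1$ for an arrow pointing away from $1/2$, and $-1$ otherwise. This gives four independent simple random walks started at $0$: the upper left and upper right walks $U^-,U^+$, and the lower ones $L^-,L^+$. For such a walk $X$, set
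\[
m_X(t)=-\min_{s\le t}X(s),\qquad \tau_X(h)=\min\{t:X(t)=-h\},\qquad
\Delta(t)=\frac1{\sqrt t}\max_X\max_{s\le t}|X(s)|.
\]
The upper arc of rank $h$ is $(1-\tau_{U^-}(h),\tau_{U^+}(h))$, and similarly for lower arcs.

Let $I$ be $[1,y]$ or $[1-y,0]$, with $y\le t$. The number of arcs of a given type with exactly one endpoint in $I$ is, for the corresponding walk $X$,
\begin{equation}\label{eq:leaving}
X(y)+2m_X(y)\le3\Delta(t)\sqrt t.
\end{equation}
The next lemma, proved in Appendix~\ref{app}, says that $\Delta$ is bounded on average over the scales.

\begin{lemma}\label{lem:tame}
There is an absolute constant $c_0\ge1$ such that, for all $r,n\ge1$,
\[
\P\Big(\sum_{i=0}^n\Delta(4^ir)>c_0n\Big)\le4^{-n}.
\]
\end{lemma}

\section{Two families of moves}\label{sec:families}

We use parameters $d,\Lambda_0,M,Q,\Lambda,\beta,r_0$, which will be fixed in this order in Section~\ref{sec:rare}. Here $d\ge4$ is an even integer, $M\ge50d$ is a multiple of $4$, $Q$ is a positive integer, $r_0$ is a power of $4$, $\Lambda_0,\Lambda\ge1$ and $\beta>0$. Set $r_j=4^{Mj}r_0$. \emph{Scale $j$} is the range of distances between $r_j$ and $r_{j+1}$.

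Let $\mu_j=\max_Xm_X(r_j)$. Scale $j$ is \emph{clean} if $m_X(r_{j+1})\ge\mu_j+\sqrt{r_j}$ for all four walks. In that case the arcs of either type with rank in $(\mu_j,\mu_j+\sqrt{r_j}]$ enclose $W(r_j)$ and lie in $W(r_{j+1})$. In particular,
\begin{equation}\label{eq:clean}
\text{if $j$ is clean, every arc with an endpoint in $W(r_j)$ lies in $W(r_{j+1})$.}
\end{equation}

\subsection{Covering the origin}
The first family of moves destroys the event $\cE$, provided that a few clean scales are available. Group the scales into consecutive sets of $Q$. Group $\ell$ extends from $s=r_{Q\ell}$ to $s'=r_{Q(\ell+1)}$.

For an upper arc $(p,q)$ covering the origin, put $g_-=m_{L^-}(1-p)$ and $g_+=m_{L^+}(q)$. This arc is \emph{degenerate} if it lies in $W(s')$ and
\[
q\ge2s,\qquad g_+>m_{L^+}(s),\qquad |g_+-g_-|\le\beta\sqrt s+1.
\]
The group is \emph{degenerate} if at least $\sqrt s/2$ upper arcs of rank at most $\Lambda\sqrt{s'}$ are degenerate. It is \emph{good} if it is not degenerate, it contains at least five clean scales, and $\Delta(s')\le\Lambda$. We denote the last event by $\cG_\ell$. Both events belong to $\cF(s')$.

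\begin{lemma}\label{lem:degenerate}
Given $\cF(s)$, the group is degenerate with probability at most $C\Lambda2^{MQ}(\beta+r_0^{-1/2})$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Fix a rank, and condition also on $U^-$, $U^+$ and $L^-$. This determines $p$, $q$ and $g_-$. When $q\ge2s$ and $g_+>m_{L^+}(s)$, the value $g_+$ is determined by the minimum of a fresh walk with $q-s\ge s$ steps. By the reflection principle, this minimum takes each value with probability at most $C/\sqrt s$. So the arc is degenerate with probability at most $C(\beta+s^{-1/2})$. We conclude by Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:cover}
There is a constant $c_2$, depending only on the parameters, such that for all $\cZ\in\cF(s)$,
\[
\P\big(\cZ\cap\cY(s')\cap\cG_\ell\cap\cE(s')\big)\le c_2\,\P\big(\cZ\cap\cY(s)\cap\cE(s')^c\big).
\]
\end{lemma}

\begin{proof}
Take a configuration in $\cG_\ell\cap\cE(s')$, and let $j_1<\dots<j_4$ be the first four clean scales of the group. Since there is a fifth one, $r_{j_4+1}\le4^{-M}s'$.
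\smallskip

\emph{Choice of the moves.}
At least $\sqrt s/2$ of the upper arcs with rank in $(\mu_{j_3},\mu_{j_3}+\sqrt s]$ are not degenerate. Let $(p,q)$ be one of them. It encloses $W(r_{j_3})$ and lies in $W(r_{j_3+1})$. As $j_2$ is clean, $g_-$ and $g_+$ both exceed $\mu_{j_2}$. Non-degeneracy then means that there are more than $\beta\sqrt s$ integers $g$ strictly between them. For each such $g$, the lower arc $(u,v)$ of rank $g$ interlaces with $(p,q)$. This gives at least $\beta s/2$ moves.

The middle block contains $W(r_{j_2})$, because $g>\mu_{j_2}$. By \eqref{eq:clean} for $j_1$, it contains every arc that meets $W(s)$. The moves are thus $(s,s')$-local. From now on we assume that $g_->g_+$, so that $p<u\le0<q<v$. The other case is its mirror image.
\smallskip

\emph{The result is not in $\cE(s')$.}
The path in the definition of $\cE(s')$ leaves $[p,q]$. It first does so through a lower arc $e$, since no upper arc leaves $[p,q]$. By \eqref{eq:clean} for $j_4$, the arc $e$ and the three blocks lie in $W(r_{j_4+1})$. Hence $e$ does not cover the origin. As no lower arc leaves $I_2\cup I_3$, there are two possibilities:
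\begin{itemize}
\item $e$ joins $I_1$ to a point on the left of $p$;
\item $e$ joins a positive point of $I_2$ to $I_3$.
\end{itemize}
In the order \eqref{eq:order}, the arc $e$ covers the origin in both cases. After the move, the points of $W(r_{j_4+1})$ are still in $W(s')$. So the path uses $e$ before leaving $W(s')$, and $\cE(s')$ fails.
\smallskip

\emph{Counting preimages.}
In the result, the outer arcs of both markers cover the origin. Consider the upper arcs that cover the origin and are enclosed by those of the upper marker. Their left endpoints are in $[u,0]$ and they leave this interval, which they already did before the move. By \eqref{eq:leaving}, the outer arc of the upper marker has rank at most $2+3\Lambda\sqrt{s'}$. The same bound holds for the lower marker, using the interval $[1,q]$. So there are at most $25\Lambda^2s'$ preimages. Since $s'/s=4^{MQ}$, Lemma~\ref{lem:counting} concludes the proof.
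\end{proof}

\subsection{Displacing a long arc}
A single arc of length $R$ at the origin can prevent all scales from being clean. This has probability of order $R^{-1/2}$, which is comparable to the density of exposed points that we want to exploit, so it cannot be neglected. The second family of moves handles such configurations.

Fix a scale $j$, and write
\[
r=r_j,\qquad T=r_{j+1},\qquad h_i=2^i\sqrt r,\qquad t_i=2^dh_i^2.
\]
An \emph{index} is an integer $i\in[M/4,M/2]$. For every index, $r\le t_{i-d}<t_i\le T/8$.

A time $t\le T/2$ is an \emph{escape time} of the walk $X$ if $X(t')>X(t-1)$ for all $t'\in[t,T/2]$. This means that the corresponding arc points away from the origin and ends outside $W(T/2)$. An index $i$ is \emph{$X$-regular} if:
\begin{itemize}
\item $X$ has at least $h_i$ escape times in $(t_{i-d},t_i]$;
\item each of the three other walks $X'$ satisfies $\tau_{X'}(h_i)>t_{i-d}$ and $\tau_{X'}(2h_i)\le t_i$.
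\end{itemize}
It is \emph{$X$-usable} if $i$, $i+d$ and $i+2d$ are $X$-regular indices and $\Delta(t_{i+2d})\le\Lambda_0$.

Scale $j$ is \emph{blocked} if, for some $X$, at least $M/10$ indices are $X$-usable. We denote this event by $\cB_j$. Scale $j$ is \emph{bad} if it is not clean, $\Delta(r)\le M^2$, and for every $X$ more than $M/50$ indices fail to be $X$-regular. Both events belong to $\cF(T)$.

\begin{lemma}\label{lem:blocked}
There is a constant $c_1$, depending only on $d$ and $\Lambda_0$, such that for all $\cZ\in\cF(r)$,
\[
\P(\cZ\cap\cY(T)\cap\cB_j)\le\frac{c_1}M\,\P(\cZ\cap\cY(r)).
\]
\end{lemma}

\begin{proof}
We treat $X=U^-$. The three other cases use the symmetric moves. Suppose that $i$ is usable, and put $\Lambda_1=2^{5d/2}\Lambda_0$, so that $\Lambda_0\sqrt{t_{i+2d}}=\Lambda_1h_i$.
\smallskip

\emph{Choice of the moves.}
Choose an escape time $t\in(t_i,t_{i+d}]$. It gives an upper arc $(p,q)$ with $q=1-t$ and $p\le-T/2$. Choose also a lower arc $(u,v)$ with rank in $(h_{i+2d},2h_{i+2d}]$. It encloses $W(t_{i+d})$ and lies in $W(t_{i+2d})$, so that $p<u<q<v$. This gives at least $h_i^2$ moves.

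The block $I_3$ contains $W(t_i)$, and its upper arrows do not change. The lower arc of rank $h_i$ encloses $W(r)$ and lies in $W(t_i)$, so the lower arrows of $W(r)$ do not change either. The moves are thus $(r,T)$-local.
\smallskip

\emph{The result remembers $i$.}
After the move, the upper marker starts at $v+1$ and ends beyond $T/4$, because $|I_1|+|I_2|\ge T/4$. So the new walk $U^+$ agrees with the old one up to time $v$, and then stays above $U^+(v)$ until time $T/4$. The new value of $m_{U^+}(T/4)$ is therefore the old value of $m_{U^+}(v)$. Since $t_{i+d}\le v\le t_{i+2d}$, the result belongs to
\[
\cH_i=\{h_i\le m_{U^+}(T/4)\le\Lambda_1h_i\}.
\]

\emph{Counting preimages.}
The outer arc of the lower marker covers the origin. By \eqref{eq:leaving} applied to $[q+1,0]$, its rank is at most $2+3\Lambda_1h_i$. Next, list from left to right the positive points whose upper arc ends beyond $T/4$. By \eqref{eq:leaving} applied to $[1,v]$, the point $v+1$ is among the first $1+3\Lambda_1h_i$ of them. So there are at most $25\Lambda_1^2h_i^2$ preimages, and Lemma~\ref{lem:counting} gives
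\[
\P\big(\cZ\cap\cY(T)\cap\{i\text{ is $X$-usable}\}\big)\le4^8\cdot25\Lambda_1^2\;\P(\cZ\cap\cY(r)\cap\cH_i).
\]
A configuration belongs to at most $1+\log_2\Lambda_1$ of the events $\cH_i$. Summing over $i$ and $X$ proves the lemma.
\end{proof}

The last lemma of this section is proved in Appendix~\ref{app}. What matters is that its bound is smaller than $(r/T)^{1/2}=2^{-M}$ by a power.

\begin{lemma}\label{lem:bad}
Let $\eta=1/1000$. There is an absolute choice of $d$ such that, for all large $M$ and for all $r_0$ and $j$,
\[
\P\big(\text{scale $j$ is bad}\mid\cF(r_j)\big)\le2^{-(1+\eta)M}.
\]
\end{lemma}

\section{Exposed points are rare}\label{sec:rare}

\begin{proposition}\label{prop:rare}
There exist $\delta_0\in(0,1)$ and $C$ such that, for all $k$, $J$ and $R$,
\[
\P\big(\cX_{k,J+1}\cap\cE(R/2)\big)\le CR^{-\delta_0}\big(\P(\cX_{k,J})+R^{-1/2}\big).
\]
\end{proposition}

\begin{proof}
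\emph{Choice of the parameters.}
Take $d$ from Lemma~\ref{lem:bad}, and set $\theta=\eta/20$ and $\Lambda_0=20c_0/\theta$. This fixes $c_1$. Take $M$ large enough for Lemma~\ref{lem:bad}, and such that
\[
M\ge4/\eta,\qquad M\ge c_0/\theta,\qquad (c_1/M)^\theta\le1/4.
\]
Set $Q=\lceil8/\theta\rceil$, $\theta'=\theta/(3Q)$ and $\Lambda=c_0M/\theta'$. Finally, take $\beta$ small and $r_0$ large, so that the bound $\rho$ of Lemma~\ref{lem:degenerate} satisfies $2\rho^{\theta'}\le4^{-M}$. All these numbers are absolute constants.

We may assume that $R$ is large. Let $K$ be the largest integer with $r_K\le R/2$, so that $4^{MK}$ is of order $R$. We consider the scales $0,\dots,K-1$ and the $\lfloor K/Q\rfloor$ complete groups that they form.
\smallskip

\emph{A typical event.}
Let $\Omega$ be the event that
\[
\sum_{i=0}^{MK}\Delta(4^ir_0)\le c_0MK,
\]
at most $(1-5\theta)K$ scales are bad, and at most $\theta'K$ groups are degenerate. We apply Lemmas~\ref{lem:tame}, \ref{lem:bad} and~\ref{lem:degenerate}, with a union bound over sets of scales and of groups. Since $(1+\eta)(1-5\theta)\ge1+\eta/2$, we get
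\begin{equation}\label{eq:Omega}
\P(\Omega^c)\le4^{-MK}+2^K2^{-(1+\eta/2)MK}+2^K\rho^{\theta'K}\le CR^{-1/2-\eta/8}.
\end{equation}

We claim that, on $\Omega$, either more than $\theta K$ scales are blocked or at least $\theta'K$ groups are good.

The bound on the sum shows that at most $\theta K$ scales have $\Delta(r_j)>M^2$. It also shows that at most $\theta K$ scales have more than $M/20$ indices with $\Delta(t_i)>\Lambda_0$. Consider any other scale that is neither clean nor bad. For some $X$, its number of $X$-usable indices is at least
\[
M/4-2d-3M/50-M/20\ge M/10,
\]
so it is blocked. Therefore, if at most $\theta K$ scales are blocked, then at least $2\theta K$ are clean.

Of these clean scales, at most $4K/Q\le\theta K/2$ belong to groups with fewer than five clean scales, and fewer than $Q\le\theta K/2$ belong to no complete group. So at least $\theta K/Q=3\theta'K$ groups contain five clean scales or more. At most $\theta'K$ groups have $\Delta(s')>\Lambda$, and at most $\theta'K$ are degenerate. The claim follows.
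\smallskip

\emph{Many blocked scales.}
Let $S$ be a set of scales. We apply Lemma~\ref{lem:blocked} to the elements of $S$ in decreasing order, taking for $\cZ$ the event that the smaller elements are blocked. As $\cY(r)$ decreases with $r$, this gives
\[
\P\Big(\cY(r_K)\cap\bigcap_{j\in S}\cB_j\Big)\le(c_1/M)^{|S|}\,\P(\cY(0)).
\]
Summing over $S$, we obtain
\begin{equation}\label{eq:manyblocked}
\P\big(\cY(r_K),\text{ more than $\theta K$ scales are blocked}\big)\le2^{-K}\,\P(\cY(0)).
\end{equation}

\emph{Many good groups.}
Write $\cE_\ell=\cE(r_{Q\ell})$ and $\cY_\ell=\cY(r_{Q\ell})$, and define the $\cF(r_{Q\ell})$-measurable weight
\[
w_\ell=\One_{\cE_\ell}\prod_{i<\ell}\big(1+c_2^{-1}\One_{\cG_i}\big).
\]
By Lemma~\ref{lem:cover}, which extends to such weights by linearity,
\begin{align*}
\E[w_{\ell+1};\cY_{\ell+1}]
&=\E[w_\ell;\cY_{\ell+1}\cap\cE_{\ell+1}]+c_2^{-1}\E[w_\ell;\cY_{\ell+1}\cap\cG_\ell\cap\cE_{\ell+1}]\\
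&\le\E[w_\ell;\cY_\ell\cap\cE_{\ell+1}]+\E[w_\ell;\cY_\ell\cap\cE_{\ell+1}^c]=\E[w_\ell;\cY_\ell].
\end{align*}
It follows that
\begin{equation}\label{eq:manygood}
\P\big(\cY(r_K)\cap\cE(r_K),\text{ at least $\theta'K$ groups are good}\big)\le(1+c_2^{-1})^{-\theta'K}\,\P(\cY(0)).
\end{equation}
Since $K$ is of order $\log R$, the proposition follows from \eqref{eq:XY}, \eqref{eq:Omega}, \eqref{eq:manyblocked} and \eqref{eq:manygood}.
\end{proof}

\section{Spread paths exist}\label{sec:existence}

\subsection{Preliminary: identifications in the Brownian limit}
Let $B^1$ and $B^2$ be independent two-sided Brownian motions. Write $s\sim_it$ if $B^i(s)=B^i(t)$ and this value is the minimum of $B^i$ between $s$ and $t$. These are the equivalence relations used in the mating of trees \cite{DMS}. A time is \emph{$i$-paired} if it is $\sim_i$-equivalent to another time. We include a proof of the following known fact.

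\begin{lemma}\label{lem:brownian}
Almost surely, $0$ is not paired, and no time is both $1$-paired and $2$-paired.
\end{lemma}

\begin{proof}
The first assertion holds because $B^i$ takes negative values arbitrarily close to $0$ on both sides.

An $i$-paired time is a running minimum time of $B^i$, read forward or backward from some other, rational, time. By L\'evy's theorem, each of these countably many sets is distributed as the zero set of a Brownian motion run from that rational time. Restrict such a motion to a compact interval that avoids its starting time. In either direction, its law is absolutely continuous with respect to that of a forward Brownian motion with Gaussian initial value. The second assertion now follows from independence, since planar Brownian motion does not hit the origin.
\end{proof}

Consequently, the union $\sim$ of $\sim_1$ and $\sim_2$ is an equivalence relation, and no class contains both a $1$-paired and a $2$-paired time.

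\subsection{A point of degree one}

\begin{proposition}\label{prop:existence}
Fix $J$ and a sequence $\lambda_n=o(n)$. Then
\[
\liminf_{n\to\infty}\P\big([-n,n]\text{ contains a $(J,\lambda_n)$-spread path}\big)\ge1/2.
\]
\end{proposition}

\begin{proof}
Let $\omega$ be the infinite noodle. Let $\hat\omega$ be obtained by deleting the point $0$ and matching the remaining arrows anew. Up to renumbering, $\hat\omega$ has the same law as $\omega$.

Consider the hybrid graph made of the lower arcs of $\omega$ and the upper arcs of $\hat\omega$. The point $0$ has degree $1$ and all other points have degree $2$, so an infinite path $\Gamma$ starts at $0$. Whether two points form an arc depends only on the arrows of the interval that they span. Hence a piece of $\Gamma$ avoiding $0$ is a path of $\omega$ if it uses no upper arc enclosing $0$, and it is a path of $\hat\omega$ if it uses no lower arc enclosing $0$.

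It is therefore enough to find, with probability tending to $1$, a $(J,\lambda_n+1)$-spread piece of $\Gamma$ in $[-n,n]\setminus\{0\}$ that does not use arcs of both types enclosing $0$.

By the theorems of Donsker and Skorokhod, we may take one copy of the model for each $n$, so that the rescaled two-sided walks of upper and lower arrows converge locally uniformly to $B^1$ and $B^2$, almost surely. We divide all positions by $n$. The endpoints of upper (resp.\ lower) arcs of the hybrid graph can then only converge to pairs with $s\sim_1t$ (resp.\ $s\sim_2t$). This has the following consequence.
\begin{itemize}
\item[$(*)$] Take pieces of $\Gamma$ that are not $(J+1,\lambda_n+1)$-spread and stay bounded after rescaling. Along a subsequence, they converge to a finite set contained in a single class of $\sim$.
\end{itemize}
Indeed, each piece is covered by $J$ intervals of length $o(n)$, and it passes from one of them to another along arcs.

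Choose a random $\alpha>0$ such that each $B^i$ goes strictly below its minimum on $[-\alpha,\alpha]$, both in $[-1/2,0]$ and in $[0,1/2]$. Then every class that meets $[-\alpha,\alpha]$ is contained in $[-1/2,1/2]$. Moreover, by recurrence, the arcs that meet $[-n,n]$ stay bounded after rescaling.

Let $y_n$ be the first point of $\Gamma$ outside $[-\alpha n,\alpha n]$. Any limit point $y$ of $y_n/n$ is non-zero, and its class meets $[-\alpha,\alpha]$. By Lemma~\ref{lem:brownian}, this class is contained in $[-1/2,1/2]\setminus\{0\}$. Let $\Gamma_n$ be the piece of $\Gamma$ that starts at $y_n$ and stops as soon as it is $(J,\lambda_n+1)$-spread.

If $\Gamma_n$ left $[-n,n]$ for infinitely many $n$, we could apply $(*)$ to $\Gamma_n$ stopped at its first exit. The class of $y$ would then contain a point outside $(-1,1)$, which is impossible.

If $\Gamma_n$ used arcs of both types enclosing $0$ for infinitely many $n$, then by $(*)$ the class of $y$ would contain times $s_i\le0\le t_i$ with $s_i\sim_it_i$, for $i=1,2$. As this class avoids $0$, we would have $s_i\ne t_i$, contradicting Lemma~\ref{lem:brownian}. So $\Gamma_n$ has the required properties for all large $n$.
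\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Take $\delta_0$ from Proposition~\ref{prop:rare}, set $\eps=\delta_0/4$, and take $J_0$ from Proposition~\ref{prop:cutting}. Put
\[
N=R^{1/2-\eps},\qquad k=\lfloor R^{1/2+\eps}\rfloor,\qquad p_J=\P(\cX_{k,J}).
\]
Say that $x$ is \emph{$J$-fast} if the points at most $k$ steps away from $x$ form a $(J,R)$-spread set. Below, ``exposed'' means $(R/2)$-exposed.

Let $J\ge J_0$. We let each point send a unit of mass to every exposed $(J+1)$-fast point at most $k$ steps away from it. On $\cX_{k,2J+2}$, some path from $0$ with at most $k$ steps is $(J+1,R)$-spread, and all the points of this path are $(J+1)$-fast. By Proposition~\ref{prop:cutting}, the expected mass sent by $0$ is at least $N(p_{2J+2}-CR^{-3})$. By Proposition~\ref{prop:rare} and the symmetry between the two types, the expected mass received by $0$ is at most $CkR^{-4\eps}(p_J+R^{-1/2})$. The two expectations are equal by translation invariance. Hence
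\[
p_{2J+2}\le CR^{-2\eps}\big(p_J+R^{-1/2}\big).
\]
Starting from $p_{J_0}\le1$ and iterating $\lceil1/(4\eps)\rceil+1$ times, we find a constant $J\ge J_0$ such that
\begin{equation}\label{eq:fast}
p_J\le CR^{-1/2-2\eps}.
\end{equation}

Now set $\gamma=\eps/2$, and let $R$ be the largest even integer not exceeding $n^{1-\gamma}$. With probability $1-O(nR^{-3})$, the conclusion of Proposition~\ref{prop:cutting} holds for all starting points in $[-n,n]$. On this event, a $(J,R)$-spread path in $[-n,n]$ with at most $k$ steps has at least $N$ points, all of them $J$-fast. By \eqref{eq:fast} and Markov's inequality, the probability that $[-n,n]$ contains $N$ such points is at most
\[
(2n+1)\,p_J/N\le CnR^{-1-\eps}.
\]
This tends to $0$, because $(1-\gamma)(1+\eps)>1$. Finally $(1-\gamma)(1/2+\eps)>1/2+\gamma$, so that $k\ge n^{1/2+\gamma}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
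By Theorem~\ref{thm:paths} and Proposition~\ref{prop:existence}, for all large $m$,
\begin{equation}\label{eq:third}
\P\big([-m,m]\text{ contains a path with at least $m^{1/2+\gamma}$ points}\big)\ge1/3.
\end{equation}
This event depends only on the arrows in $[-m,m]$. We show that $\delta=\gamma/4$ is suitable.

(i) Given $k$, take $m=\lceil k^{2/(1+2\gamma)}\rceil$. On the event in \eqref{eq:third}, at least $k$ points of $[-m,m]$ belong to a component of size at least $k$. By translation invariance, for large $k$,
\[
\P(|\cC_0|\ge k)\ge\frac{k}{3(2m+1)}\ge\frac17\,k^{-1+4\gamma/(1+2\gamma)}\ge k^{-1+\delta}.
\]

(ii) A uniform meandric system of size $n$ is obtained by conditioning both words of arrows on $[1,2n]$ to be well-parenthesized. This event has probability $(4^{-n}\Cat_n)^2$, which is of order $n^{-3}$. Take $m=\lfloor n^{1-\gamma}\rfloor$. The interval $[1,2n]$ contains at least $n^\gamma/2$ disjoint translates of $[-m,m]$, which are independent before the conditioning. By \eqref{eq:third}, the conditional probability that no loop has at least $m^{1/2+\gamma}$ points is at most
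\[
Cn^3(2/3)^{n^\gamma/2}\le\exp(-n^\delta)
\]
for large $n$. Since $\gamma<1/4$, we also have $m^{1/2+\gamma}\ge n^{1/2+\delta}$ for large $n$.
\end{proof}

\appendix

\section{Two estimates on simple random walks}\label{app}

We use the standard bounds $\P(\tau_X(h)>t)\le Ch/\sqrt t$ and $\P(\tau_X(h)\le t)\le t/h^2$. All constants in this appendix are absolute.

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
Put $u_i=4^ir$ for $i\ge0$, and $u_{-1}=0$. The variables
\[
\xi_i=u_i^{-1/2}\max_X\max_{u_{i-1}\le t\le u_i}|X(t)-X(u_{i-1})|
\]
are independent, and $\E[e^{\xi_i}]\le C$ by the maximal form of Hoeffding's inequality. We have $\Delta(u_i)\le\sum_{l\le i}2^{l-i}\xi_l$, so the sum in the lemma is at most $2\sum_{l\le n}\xi_l$. By Markov's inequality, the probability in question is at most $C^{n+1}e^{-c_0n/2}$. This is at most $4^{-n}$ if $c_0$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
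Let $i_0=M/4$.
\smallskip

\emph{A general estimate.}
Consider increasing random times $\sigma_i$, for $i_0\le i\le M/2+1$. Suppose that $\zeta_{i_0}=\sigma_{i_0}$ and the increments $\zeta_i=\sigma_i-\sigma_{i-1}$ are independent, and that for $y\ge1$,
\begin{equation}\label{eq:tails}
\P(\zeta_i>yh_i^2)\le Cy^{-1/2}\quad(i\ge i_0),\qquad \P(\zeta_i\le h_i^2/y)\le C/y\quad(i>i_0).
\end{equation}
Say that an index $i$ \emph{fails} unless $\sigma_i>t_{i-d}=2^{-d}h_i^2$ and $\sigma_{i+1}\le t_i$. We claim that, for $d$ large and then $M$ large,
\begin{equation}\label{eq:fail}
\P(\text{more than $M/200$ indices fail})\le e^{-M/1000}.
\end{equation}

If $\zeta_l\le2^{d+i-l-2}h_l^2$ for all $l\le i+1$, then summing over $l$ gives $\sigma_{i+1}\le t_i$. So the number of failing indices is at most $1+\sum_lN_l$, where
\[
N_l=\One\big[l>i_0,\ \zeta_l\le2^{-d}h_l^2\big]+\#\big\{i\ge l-1:\ \zeta_l>2^{d+i-l-2}h_l^2\big\}.
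\]
The $N_l$ are independent, and \eqref{eq:tails} gives $\P(N_l\ge y)\le C2^{-(d+y)/2}$ for integers $y\ge1$. As $e^{1/4}<\sqrt2$, we get $\E[e^{N_l/4}]\le1+C2^{-d/2}$. The probability in \eqref{eq:fail} is thus at most $e^{1/4-M/800}(1+C2^{-d/2})^M$, which proves the claim.
\smallskip

\emph{Reduction to one constrained walk.}
Condition on $\cF(r)$, and assume that $\Delta(r)\le M^2$. Put $H=M^2\sqrt r$. For large $M$ we have $3H<h_{i_0}$. If the scale is not clean, then some walk $X$ is such that $X+2H$ stays positive on $[r,T]$. Fix $X$, and call this event $\mathcal A$. Note that $x=X(r)+2H$ lies in $[H,3H]$.

Each of the three other walks $X'$ is independent of $\mathcal A$, and \eqref{eq:tails} holds for $\sigma_i=\tau_{X'}(h_i)$. An index that does not fail satisfies the condition on $X'$ in the definition of regularity.
\smallskip

\emph{The constrained walk.}
Let $\P^\uparrow$ be the law under which $X+2H$, from time $r$ on, is a simple random walk conditioned to stay positive. This is the Doob transform by the function $y\mapsto y$. A walk started at $y$ stays positive for $T/2$ steps with probability at most $Cy/\sqrt T$. Hence, for every event $\mathcal A'$ determined by $X$ up to time $T/2$,
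\begin{equation}\label{eq:doob}
\P\big(\mathcal A\cap\mathcal A'\mid\cF(r)\big)\le\frac{Cx}{\sqrt T}\,\P^\uparrow(\mathcal A')\le CM^22^{-M}\,\P^\uparrow(\mathcal A').
\end{equation}

By Pitman's theorem \cite{Pitman}, the conditioned walk started at $1$ can be written as $1+2\bar S-S$, where $S$ is a simple random walk started at $0$ and $\bar S$ is its running maximum. Its last visit to the height $y$ takes place one step before $S$ first hits $y$. The conditioned walk started at $x$ is obtained by deleting the part before the first visit to $x$. It follows that \eqref{eq:tails} holds under $\P^\uparrow$ if we let $\sigma_i-1$ be the time of the last visit of $X+2H$ to $h_i$.

For each height in $[h_i,2h_i]$, the time following the last visit belongs to $[\sigma_i,\sigma_{i+1}]$. If $i$ does not fail, these are escape times in $(t_{i-d},t_i]$, so the condition on $X$ in the definition of regularity holds. That condition is determined by $X$ up to time $T/2$, so \eqref{eq:doob} applies to it.
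\smallskip

\emph{Conclusion.}
If more than $M/50$ indices are not $X$-regular, then one of the four walks violates its condition for more than $M/200$ indices. We apply \eqref{eq:fail} and \eqref{eq:doob}, and sum over $X$. The scale is bad with conditional probability at most $CM^22^{-M}e^{-M/1000}$. This is at most $2^{-(1+\eta)M}$ for large $M$.
\end{proof}

\end{document}
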